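\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[lemma]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\ve}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title{Diffeomorphisms with trivial centralizer are $C^r$ dense\\ for every finite $r$}
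\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every closed connected manifold and for every finite $r>1$, the diffeomorphisms that commute only with their iterates are dense in the $C^r$ topology. This settles Smale's twelfth problem for finite $r$. These diffeomorphisms form a residual set if $r$ is not an integer, or if the Euler characteristic is nonzero. In the remaining cases, the centralizer of the generic diffeomorphism is the closure of the group of its iterates.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The centralizer problem beyond $\Diff^1(M)$}

A Riemannian metric is easily deprived of its isometries: make many small dents in it, no two of the same size. An isometry has to send each dent to itself, so it can hardly move any point. For a diffeomorphism $f$ this plan meets an obvious objection. A map commuting with $f$ need not preserve any geometry, and a dent made in $f$ near a nonperiodic point disappears after a local change of coordinates. We show that the plan nevertheless succeeds in every finite regularity, if each dent is replaced by a train of small waves laid along a suitable piece of orbit.

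Let $M$ be a closed connected smooth manifold of dimension $d\geq1$, and let $\Diff^r(M)$ be its group of $C^r$ diffeomorphisms. When $r$ is not an integer, the topology is that of the H\"older norm. The \emph{centralizer} of $f$ is
$$Z^r(f)=\{g\in\Diff^r(M): gf=fg\},$$
and it is \emph{trivial} if it equals $\langle f\rangle=\{f^k:k\in\ZZ\}$. We call $f$ \emph{rigid} if $f^{n_i}\to\id$ in $\Diff^r(M)$ for some sequence $n_i\to+\infty$.

\begin{maintheo}
Let $M$ be any closed connected manifold and let $1<r<\infty$.
\begin{enumerate}
\item The diffeomorphisms with trivial centralizer are dense in $\Diff^r(M)$.
\item They form a residual subset of $\Diff^r(M)$ if $r$ is not an integer, or if the Euler characteristic of $M$ is nonzero.
\item If $r$ is an integer, there is a residual set $\cR\subset\Diff^r(M)$ such that, for every $f\in\cR$,
$$Z^r(f)=\overline{\langle f\rangle},$$
the closure being taken in the $C^r$ topology. A diffeomorphism $f\in\cR$ has trivial centralizer if and only if it is not rigid. In particular its centralizer is trivial if it has a periodic point, or a point that is not recurrent.
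\end{enumerate}
\end{maintheo}

The theorem addresses the following question, whose first part is Problem~12 of Smale's list.

\begin{ques}[\cite{Sm1,Sm2}]
Is the set of diffeomorphisms with trivial centralizer dense in $\Diff^r(M)$? Is it residual? Is its interior dense?
\end{ques}

For $r=1$, Bonatti, Crovisier and Wilkinson \cite{BCW} proved that this set is residual, and with Vago \cite{BCVW} that its interior is not dense. The first of these results is the closest to ours, and has remained the strongest general one (see \cite{DWWX,Pe} for recent accounts). Combined with it, the Main Theorem gives density for all finite $r\geq1$.

For $r>1$, earlier results restrict the dimension or the dynamics. Kopell \cite{Ko} treated the circle for $r\geq2$. Palis and Yoccoz \cite{PY1,PY2} treated $C^\infty$ Axiom~A diffeomorphisms with strong transversality, and Fisher \cite{Fi} weakened the transversality hypothesis. Burslem \cite{Bu} studied partially hyperbolic systems. Rocha and Varandas \cite{RV} obtained generic triviality on hyperbolic basic sets for every $r$. Several of these results give open sets, or allow $r=\infty$, and so are not contained in ours.

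\subsection{What is left open}

We prove nothing for $r=\infty$; Remark~\ref{r.loss} explains why the method stops there. Nor do we decide whether trivial centralizers are residual when $r\geq2$ is an integer and the Euler characteristic vanishes. By item~3, that is equivalent to a question in which centralizers no longer appear.

\begin{ques}
Do the rigid diffeomorphisms form a meager subset of $\Diff^r(M)$?
\end{ques}

A very weak $C^r$ closing lemma would suffice, namely the density of the diffeomorphisms that have at least one periodic point. Indeed such a point can be made hyperbolic, after which it persists and prevents rigidity.

\subsection{Marking orbits: the structure of the proof}

If $g$ commutes with $f$, the sums of $\log|\det Df|$ along the orbits of $x$ and of $g(x)$ differ by a bounded amount. The $C^1$ theory \cite{To,BCW} rests on violating this bound. In higher regularity the jacobian can no longer be changed by a definite amount in a tiny ball. We replace it by a finite difference of high order, taken at a small scale $\rho$.

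A wave of $C^r$ size one and of frequency $\xi/\rho$, where $\xi$ is a covector, contributes about $|\xi|^{1-r}$ to this difference. Along an orbit $(x_n,\xi_n)$ of the cotangent map, the contributions of suitably chosen waves add up. A commuting map that is bounded in $C^r$ can only absorb an amount comparable to the two end terms. Invariance of the Liouville measure provides, in almost every orbit, a segment on which the sum of the $|\xi_n|^{1-r}$ is much larger than its end terms. Waves placed on that segment therefore \emph{mark} it: the commuting map must send it close to a shifted copy of itself.

The length of these segments has a bound that is independent of the orbit. This takes the place of the large derivative property of \cite{BCW}. For integer $r$ we mark many orbits, each at a much smaller scale than the previous one (Theorem~A). For noninteger $r$, waves at infinitely many scales can be added without decreasing their size, and a random choice then marks almost every orbit of every nearby diffeomorphism (Theorem~B).

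Two further ideas are borrowed from \cite{BCW}. One is to work with compact sets of commuting maps and to use semicontinuity. The other is to pass from a bounded exponent to a constant one by connectedness. Spreading a perturbation along an orbit goes back to Pugh \cite{Pu}. The form of item~3 recalls King's weak closure theorem \cite{Ki}, which we do not use.

\section{Reduction to two perturbation results}

\subsection{Background and notation}

We embed $M$ in some $\RR^q$ and use the induced metric to identify covectors with tangent vectors. Let $\Pi_x$ be the orthogonal projection onto $T_xM$. As a chart at $x$ we use the local inverse $\psi_x$ of $y\mapsto\Pi_x(y-x)$, defined on a ball of $T_xM$ whose radius is small and independent of $x$. Thus $\psi_x(w)=x+w+O(|w|^2)$. Let $p$ be the nearest point projection from a tubular neighborhood onto $M$, so that $Dp(x)=\Pi_x$ for $x\in M$.

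Write $r=\ell-1+\alpha$, where $\ell=\lceil r\rceil\geq2$ and $0<\alpha\leq1$. For a map $F$ defined on a ball or on a Euclidean space, let $\|F\|_0$ be its uniform norm, let $[F]_r$ be the $\alpha$-H\"older constant of $D^{\ell-1}F$, and set
$$\|F\|_r=\max\{\|F\|_0,\dots,\|D^{\ell-1}F\|_0,[F]_r\}.$$
If $r$ is an integer and $F$ is $C^r$, then $[F]_r=\|D^rF\|_0$. For $b\colon M\to\RR^q$ we put $\|b\|_r=\sup_x\|b\circ\psi_x\|_r$. The distance $\|f-f'\|_r$ makes $C^r(M,M)$ a complete metric space, in which $\Diff^r(M)$ is open. For integer $r$, $\Diff^r(M)$ is a separable topological group.

For $K\geq1$, let $\cB_K$ be the set of $C^1$ diffeomorphisms $g$ with $\|g\|_r\leq K$ and $\|Dg^{-1}\|_0\leq K$, and let
$$Z_K(f)=\{g\in\cB_K: gf=fg\}.$$
Every $C^r$ diffeomorphism belongs to some $\cB_K$. By the Arzel\`a--Ascoli theorem, $\cB_K$ is compact in the $C^1$ topology, and $\|\cdot\|_r$ is lower semicontinuous under uniform convergence. Composition and inversion of homeomorphisms of $M$ are continuous for uniform convergence. Extracting subsequences gives the following.

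\begin{lemma}\label{l.closed}
If $\cC\subset\cB_K$ is compact, then the set $\cF_\cC$ of those $f\in\Diff^r(M)$ that commute with some element of $\cC$ is closed in $\Diff^r(M)$ for the uniform distance.
\end{lemma}

Let $\cH_n$ be the set of $f\in\Diff^r(M)$ whose periodic points of period at most $n$ are hyperbolic. By the Kupka--Smale theorem \cite{PM}, $\cH_n$ is $C^1$ open and $C^r$ dense, so $\cH=\bigcap_n\cH_n$ is residual.

The usual proof of density also covers noninteger $r$. Given $f\in\cH_{n-1}$, take a finite-dimensional smooth family $\phi_s$ of $C^\infty$ diffeomorphisms, with $\phi_0=\id$, such that $(s,x)\mapsto(x,(\phi_sf)^n(x))$ is transverse to the diagonal for small $s$. Sard's theorem, for $C^1$ maps between manifolds of equal dimension, gives arbitrarily small $s$ for which the fixed points of $(\phi_sf)^n$ are nondegenerate. Composing on the left with local homotheties close to the identity then makes them hyperbolic.

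\subsection{The perturbation results}

\begin{theoA}
Let $r\geq2$ be an integer. For any $K,\Lambda\geq1$ and $\ve>0$ there is $N=N(K,\Lambda,\ve)$ with the following property. For every $f\in\cH\cap\cB_\Lambda$ and every $\eta>0$ there is $f'\in\Diff^r(M)$ such that:
\begin{itemize}
\item $\|f'-f\|_r<\ve$ and $\|f'-f\|_0<\eta$;
\item every $g\in Z_K(f')$ satisfies $\|g-f^k\|_0<\eta$ for some $|k|\leq N$.
\end{itemize}
\end{theoA}

It is essential that $N$ does not depend on $\eta$.

\begin{theoB}
Suppose that $r>1$ is not an integer. For every $K\geq1$, the set of $f$ such that $Z_K(f)\subset\langle f\rangle$ contains an open and dense subset of $\Diff^r(M)$.
\end{theoB}

Intersecting over all integers $K$, Theorem~B gives the Main Theorem for noninteger $r$. In the rest of this section $r$ is an integer, and we deduce the Main Theorem from Theorem~A.

\begin{rema}\label{r.loss}
Theorem~A becomes false if $f'$ is required to be $\ve$-close to $f$ in $C^s$ for some $s>r$. Let $f$ be an irrational rotation and let $K$ be large. By interpolation, $f'$ would tend to $f$ in $C^r$ as $\eta\to0$, and $g=(f')^{N+1}$ would contradict the conclusion.
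\end{rema}

\subsection{Density of trivial centralizers}

\begin{proof}[Proof of item 1 from Theorem A]
Take $f_0\in\cH$. Let $\ve>0$ be so small that the closed ball of radius $\ve$ around $f_0$ in $C^r(M,M)$ lies in some $\cB_\Lambda$. Put $\ve_i=2^{-i}\ve$ for $i\geq1$, and fix in advance an increasing sequence of integers $N_i\geq N(i,\Lambda,\ve_i)$.

We construct maps $f_i\in\cH$ with $\|f_i-f_{i-1}\|_r<\ve_i$, decreasing numbers $\eta_i>0$, and nested sets $V_i\subset\Diff^r(M)$. Each $V_i$ is a closed ball of positive radius around $f_i$ for the uniform distance. The radius of $V_0$ is arbitrary.

Suppose that $f_{i-1}$ and $V_{i-1}$ are given. Since $f_{i-1}\in\cH$, its iterates are pairwise distinct. So for $\eta_i$ small enough, $f_{i-1}$ satisfies the first of the following two conditions on a map $f$:
\begin{enumerate}
\item[(a)] $\|f^k-f^{k'}\|_0>2\eta_i$ for all distinct $k,k'\in[-N_{i+1},N_{i+1}]$;
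\item[(b)] every $g\in Z_i(f)$ satisfies $\|g-f^k\|_0<\eta_i$ for some $|k|\leq N_i$.
\end{enumerate}
Since $\cB_i$ is compact, the set $\cO_i\subset\Diff^r(M)$ defined by (a) and (b) is open for the uniform distance. Apply Theorem~A to $f_{i-1}$, with the constants $i,\Lambda,\ve_i$ and with $\eta$ very small. We get a map in $\cO_i$ and in the interior of $V_{i-1}$, at $C^r$ distance less than $\ve_i$ from $f_{i-1}$. These conditions are $C^r$ open, so some $f_i\in\cH$ satisfies them. We then choose $V_i\subset\cO_i\cap V_{i-1}$.

The sequence $(f_i)$ converges in $C^r$ to a diffeomorphism $f$ with $\|f-f_0\|_r\leq\ve$. This limit lies in every $V_i$, hence in every $\cO_i$. Let $g\in Z_K(f)$. For each $i\geq K$, (b) gives $|k_i|\leq N_i$ with $\|g-f^{k_i}\|_0<\eta_i$. Then $\|f^{k_i}-f^{k_{i+1}}\|_0<2\eta_i$, and (a) forces $k_i=k_{i+1}$. We may arrange that $\eta_i\to0$, so $g$ is an iterate of $f$. As $K$ is arbitrary, $Z^r(f)=\langle f\rangle$.
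\end{proof}

\subsection{The generic centralizer}

\begin{proof}[Proof of items 2 and 3 from Theorem A]
Consider the countably many sets
$$\cC=\{g\in\cB_K:\|g-h\|_r\leq1/j\},$$
where $j,K$ are positive integers and $h$ runs through a countable dense subset of $\Diff^r(M)$. They are compact for the uniform distance. Each $\cF_\cC$ is closed by Lemma~\ref{l.closed}, so its boundary in the $C^r$ topology is nowhere dense. Hence $\cR=\cH\setminus\bigcup_\cC\partial\cF_\cC$ is residual.

Let $f\in\cR$, $g\in Z^r(f)$ and $j\geq1$. Choose a set $\cC\subset\cB_K$ of radius $1/j$ containing $g$. Then $f$ lies in $\cF_\cC$ and not on its boundary, so $\cF_\cC$ contains a $C^r$ ball of some radius $\ve$ around $f$. For this $\ve$ and any $\eta$, the map $f'$ of Theorem~A commutes with an element of $\cC$. Thus $\cC$ is within uniform distance $\eta$ of the finite set $\{f^k:|k|\leq N\}$, which does not depend on $\eta$. By compactness some $f^k$ belongs to $\cC$, and $\|g-f^k\|_r\leq2/j$. This proves $Z^r(f)\subset\overline{\langle f\rangle}$. The reverse inclusion is clear.

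If $\langle f\rangle$ is not closed, there is a convergent sequence $f^{k_i}$ with $|k_{i+1}-k_i|\to\infty$. Then $f^{|k_{i+1}-k_i|}\to\id$ and $f$ is rigid. Conversely, suppose that $f\in\cR$ is rigid. As $f$ has infinite order, the completely metrizable group $\overline{\langle f\rangle}$ has no isolated point, so it is uncountable.

All points are recurrent under a rigid map. A rigid map has no hyperbolic periodic point: if $f^P(x)=x$ and $f^{n_i}\to\id$, then $(Df^P(x))^{n_i}$ tends to the identity. Since $\cR\subset\cH$, item~3 follows.

Finally, a rigid map has a positive iterate homotopic to the identity. If the Euler characteristic is nonzero, this iterate has a fixed point by the Lefschetz theorem. In that case no element of $\cR$ is rigid, which proves item~2.
\end{proof}

\section{An obstruction to commutation along orbit segments}

In this section $r>1$ is any real number.

\subsection{Segments of bounded length}

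\begin{defi}
Let $L>0$. An \emph{$L$-segment} of length $m\geq1$ for $f$ is a sequence $(x_n,\xi_n)_{0\leq n\leq m}$ such that the points $x_n=f^n(x_0)$ are distinct, the vectors $\xi_n\in T_{x_n}M$ satisfy $|\xi_0|=1$ and $\xi_n=Df(x_n)^*\xi_{n+1}$, and
$$\sum_{n=0}^{m-1}|\xi_n|^{1-r}>L\left(|\xi_0|^{1-r}+|\xi_m|^{1-r}\right).$$
\end{defi}

\begin{lemma}\label{l.segment}
For every $L$ there is an integer $N(L)$ with the following property. If a $C^1$ diffeomorphism $f$ has finitely many periodic points of period at most $N(L)$, then the orbit of Lebesgue almost every point carries an $L$-segment of length at most $N(L)$.
\end{lemma}

\begin{proof}
Choose $J$ with $(1+1/L)^J>e(2J+1)$, and set $N(L)=2J$.

The map $(x,\xi)\mapsto(f(x),(Df(x)^*)^{-1}\xi)$ preserves the Liouville measure, since its jacobians on the base and on the fibers cancel. Write $(x_n,\xi_n)$ for the $n$th iterate of $(x,\xi)$. For $n\neq0$, the set where $|\xi_n|<n^{-2}$ has measure $C|n|^{-2d}$, which is summable. By the Borel--Cantelli lemma, for almost every $x$ there is $\xi\neq0$ such that the numbers $w_n=|\xi_n|^{1-r}$, $n\in\ZZ$, grow at most polynomially. We may assume that $x$ is not periodic of period at most $2J$.

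Let $n_0$ maximize $w_ne^{-|n|/J}$. Then $w_{n_0+i}\leq ew_{n_0}$ for $|i|\leq J$. Put $s_j=\sum_{|i|\leq j}w_{n_0+i}$, and suppose that
$$s_{j-1}\leq L(w_{n_0-j}+w_{n_0+j})\qquad\text{for all }1\leq j\leq J.$$
Then $s_j\geq(1+1/L)s_{j-1}$, and
$$(1+1/L)^Jw_{n_0}\leq s_J\leq e(2J+1)w_{n_0},$$
contrary to the choice of $J$. So the supposed inequality fails for some $j$. The times from $n_0-j$ to $n_0+j$ give an $L$-segment, after multiplying $\xi$ by a constant.
\end{proof}

\begin{lemma}\label{l.glue}
Let $f\in\cH_{2N}$ and let $g$ be a $C^1$ diffeomorphism commuting with $f$. Suppose that $g(x)\in\{f^k(x):|k|\leq N\}$ for a set of points $x$ whose orbits have dense union. Then $g=f^k$ for some $|k|\leq N$.
\end{lemma}

\begin{proof}
The sets $\{g=f^k\}$, $|k|\leq N$, are closed and $f$-invariant, so they cover $M$. The union of their interiors is then dense. Hence the closed sets
$$P_k=\{x: g(x)=f^k(x),\ Dg(x)=Df^k(x)\},\qquad |k|\leq N,$$
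also cover $M$. A point of $P_k\cap P_{k'}$ with $k\neq k'$ would be a fixed point of $f^{k-k'}$ with derivative the identity, which is impossible as $f\in\cH_{2N}$. Since $M$ is connected, one of the $P_k$ equals $M$.
\end{proof}

\subsection{A chain rule for finite differences}

Write $\Delta_vF(w)=F(w+v)-F(w)$. Since $\Delta_v^{\ell-1}F$ is an average of translates of $D^{\ell-1}F(v,\dots,v)$, we have $|\Delta_v^\ell F|\leq[F]_r|v|^r$.

A \emph{probe} is a triple $\mathbf x=(x,v,v')$ with $v,v'\in T_xM$. Its image under a $C^1$ map $h\colon M\to M$ is $h\mathbf x=(h(x),Dh(x)v,Dh(x)v')$. For $b\colon M\to\RR^q$, for small $\rho>0$ and for $0\leq t\leq T_\rho:=(\log\rho)^2$, we define
$$\sD_{\rho,t}b(\mathbf x)=\rho^{-r}\,\Delta_{\rho v}^\ell\Delta_{\rho v'}^\ell(b\circ\psi_x)(t\rho v).$$
We often omit the indices. The translation parameter $t$ is needed only for Theorem~B. The expression is linear in $b$, and
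\begin{equation}\label{e.bound}
|\sD b(\mathbf x)|\leq2^\ell\|b\|_r\min\{|v|,|v'|\}^r,
\qquad
|\sD b(\mathbf x)|\leq4^\ell\rho^{-r}\|b\|_0.
\end{equation}

\begin{lemma}\label{l.chain}
Let $h,h'\colon M\to M$, and let $b$ map $M$ into a fixed compact subset of the domain of $p$. As $\rho\to0$,
\begin{align}
\sD(h\circ h')(\mathbf x)&=\sD h(h'\mathbf x)+Dh(h'(x))\,\Pi_{h'(x)}\sD h'(\mathbf x)+o(1),\label{e.chain}\\
\sD(p\circ b)(\mathbf x)&=Dp(b(x))\,\sD b(\mathbf x)+o(1).\label{e.proj}
\end{align}
The errors are uniform for $t\in[0,T_\rho]$, for bounded probes, and for $h,h',b$ bounded in the norm $\|\cdot\|_r$.
\end{lemma}

\begin{proof}
Let $F,G$ be maps defined near the origin of Euclidean spaces, with bounded norms $\|\cdot\|_r$ and with $F(0)=0$. Put $A=DF(0)$ and $\beta=\min\{1,r-1\}$. We claim that
\begin{equation}\label{e.taylor}
G(F(w))=G(Aw)+DG(0)F(w)+Q(w)+O(|w|^{r+\beta})
\end{equation}
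for a polynomial $Q$ of degree at most $\ell$, with a uniform constant.

Write $F=P_F+R_F$ and $G=P_G+R_G$, where $P_F,P_G$ are the Taylor polynomials of degree $\ell-1$. We have $R_F(w)=O(|w|^r)$, $DR_G(w)=O(|w|^{r-1})$ and $F(w)=Aw+O(|w|^{1+\beta})$. Therefore
\begin{align*}
R_G(F(w))&=R_G(Aw)+O(|w|^{r+\beta}),\\
P_G(F(w))&=P_G(P_F(w))+DG(0)R_F(w)+O(|w|^{r+1}).
\end{align*}
The terms of $P_G\circ P_F$ of degree greater than $\ell$ are $O(|w|^{r+1})$. Adding the two lines, and substituting $R_G=G-P_G$ and $R_F=F-P_F$, proves \eqref{e.taylor}.

Now apply $\rho^{-r}\Delta_{\rho v}^\ell\Delta_{\rho v'}^\ell$ to \eqref{e.taylor} at the point $t\rho v$. This difference has order $2\ell$, so it annihilates $Q$. It only involves points with $|w|=O(\rho T_\rho)$, so the error contributes $O(\rho^\beta T_\rho^{r+\beta})=o(1)$.

The choice $G=h\circ\psi_{h'(x)}$ and $F=\Pi_{h'(x)}(h'\circ\psi_x-h'(x))$ gives \eqref{e.chain}. The choice $G=p(b(x)+\cdot)$ and $F=b\circ\psi_x-b(x)$ gives \eqref{e.proj}, because in that case $G$ is smooth and the term $G(Aw)$ contributes $O(\rho^{2\ell-r})$.
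\end{proof}

\subsection{Choice of constants, and the obstruction}\label{ss.constants}

All our perturbations have the form
$$f_u=p\circ(f+u|_M),\qquad u\colon\RR^q\to\RR^q.$$
Fix $K,\Lambda\geq1$ and $\ve>0$. The formula $f_u-f=\int_0^1Dp(f+su)u\,ds$ shows that $\|f_u-f\|_r=O(\|u\|_r)$, uniformly for $f\in\cB_\Lambda$. As $\cB_\Lambda$ is $C^1$ compact, we can choose $a>0$ such that
\begin{equation}\label{e.a}
f\in\cB_\Lambda,\ \|u\|_r\leq4a\quad\Longrightarrow\quad f_u\in\cB_{2\Lambda},\ \|f_u-f\|_r<\ve.
\end{equation}
We then set
$$c=2^\ell\pi^rK^2,\qquad L=3\Lambda(c+1)/a,\qquad N=N(L).$$

Consider $f\in\cB_{3\Lambda}$, $g\in Z_K(f)$, and an $L$-segment $(x_n,\xi_n)$ for $f$ of length $m\leq N$. Let $\mathbf x_n=(x_n,v_n,v_n')$ be the probes determined by
$$\mathbf x_{n+1}=f\mathbf x_n,\qquad v_0=\pi\xi_0/|\xi_0|^2,\qquad v_m'=\pi\xi_m/|\xi_m|^2.$$
Thus one vector is adapted to each end of the segment, and for all $n$,
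\begin{equation}\label{e.pi}
\langle\xi_n,v_n\rangle=\langle\xi_n,v_n'\rangle=\pi.
\end{equation}
Put $y_n=g(x_n)$ and $\mathbf y_n=g\mathbf x_n$, and define $\zeta_n\in T_{y_n}M$ by $Dg(x_n)^*\zeta_n=\xi_n$. Commutation gives $\zeta_n=Df(y_n)^*\zeta_{n+1}$.

A tuple $(\mathbf x_n,\xi_n,\mathbf y_n,\zeta_n)_{0\leq n\leq m}$ obtained in this way will be called a \emph{configuration}. There is $\Gamma\geq1$, depending only on $K,\Lambda,N$, such that in every configuration all tangent vectors have norm at most $\Gamma$, and $|\xi_n|\geq1/\Gamma$. To a configuration we attach a number and a linear functional:
\begin{align*}
\sigma&=a\sum_{n=0}^{m-1}|\xi_{n+1}|\,|\xi_n|^{-r},\\
S_{\rho,t}(b)&=\sum_{n=0}^{m-1}\langle\xi_{n+1},\sD_{\rho,t}b(\mathbf x_n)\rangle-\sum_{n=0}^{m-1}\langle\zeta_{n+1},\sD_{\rho,t}b(\mathbf y_n)\rangle.
\end{align*}

\begin{prop}\label{p.obstruction}
Every configuration satisfies $\sigma\geq1$. If it comes from the pair $(f,g)$, then
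$$|S_{\rho,t}(f)|\leq\sigma-1+o(1)\qquad\text{as }\rho\to0,$$
uniformly in $f$, $g$, the segment and $t\in[0,T_\rho]$.
\end{prop}

\begin{proof}
Let $E=|\xi_0|^{1-r}+|\xi_m|^{1-r}\geq1$. Since $|\xi_{n+1}|\geq|\xi_n|/(3\Lambda)$, the definition of an $L$-segment gives $\sigma\geq(c+1)E\geq cE+1$.

Apply \eqref{e.chain} to both sides of $g\circ f=f\circ g$ at the probe $\mathbf x_n$, and take the scalar product with $\zeta_{n+1}$:
$$\langle\zeta_{n+1},\sD g(\mathbf x_{n+1})\rangle+\langle\xi_{n+1},\sD f(\mathbf x_n)\rangle
=\langle\zeta_{n+1},\sD f(\mathbf y_n)\rangle+\langle\zeta_n,\sD g(\mathbf x_n)\rangle+o(1).$$
When we sum over $n<m$, the terms containing $\sD g$ telescope:
$$S_{\rho,t}(f)=\langle\zeta_0,\sD g(\mathbf x_0)\rangle-\langle\zeta_m,\sD g(\mathbf x_m)\rangle+o(1).$$
We have $|\zeta_n|\leq K|\xi_n|$, $|v_0|=\pi/|\xi_0|$ and $|v_m'|=\pi/|\xi_m|$. So \eqref{e.bound} yields $|S_{\rho,t}(f)|\leq cE+o(1)$.
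\end{proof}

\subsection{Waves}

We shall contradict Proposition~\ref{p.obstruction} using the maps
$$W_{\theta,\tau,\mathbf e}(z)=|\theta|^{-r}\cos(\langle\theta,z\rangle+\tau)\,\mathbf e,\qquad z\in\RR^q,$$
where $\theta\in\RR^q\setminus\{0\}$, $\tau\in\RR/2\pi\ZZ$, and $\mathbf e$ is a unit vector. They satisfy $[W_{\theta,\tau,\mathbf e}]_r\leq2$. Given a segment, we write $W_n$ for the wave with parameters $(\xi_n,0,\xi_{n+1}/|\xi_{n+1}|)$. By \eqref{e.pi}, each of $\Delta_{v_n}$ and $\Delta_{v_n'}$ multiplies $W_n$ by $-2$. Hence
\begin{equation}\label{e.signal}
a\sum_{n=0}^{m-1}\langle\xi_{n+1},\Delta_{v_n}^\ell\Delta_{v_n'}^\ell W_n(0)\rangle=4^\ell\sigma.
\end{equation}

To localize waves, fix a smooth compactly supported function $\chi\geq0$ on $\RR^q$, equal to $1$ near the origin, with $\sum_{\nu\in\ZZ^q}\chi(z-\nu)=1$. For $R\geq1$ put $\chi_\nu(z)=\chi(z/R-\nu)$.

\begin{lemma}\label{l.cutoff}
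Let $\cW$ be a set of smooth maps $W\colon\RR^q\to\RR^q$ with $[W]_r\leq2$, whose derivatives of orders $0,\dots,\ell$ are uniformly bounded. If $R$ is large enough, then $[\sum_\nu\chi_\nu W^\nu]_r\leq3$ for every choice of maps $W^\nu\in\cW$.
\end{lemma}

\begin{proof}
Expand the derivative of order $\ell-1$ of the sum. The terms in which $\chi_\nu$ is differentiated are $O(1/R)$ together with their first derivatives, and their supports have bounded overlap. They contribute $O(1/R)$ to the H\"older constant. What remains is $\sum\chi_\nu V_\nu$, with $V_\nu=D^{\ell-1}W^\nu$. Its increment between $z$ and $z'$ is at most
$$\sum_\nu\chi_\nu(z)|V_\nu(z)-V_\nu(z')|+\sum_\nu|\chi_\nu(z)-\chi_\nu(z')|\,|V_\nu(z')|,$$
which is bounded by $(2+O(R^{-\alpha}))|z-z'|^\alpha$.
\end{proof}

Finally, for $U\colon\RR^q\to\RR^q$ we write $U^\rho(z)=\rho^rU(z/\rho)$. This rescaling satisfies
\begin{equation}\label{e.scale}
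[U^\rho]_r=[U]_r,\qquad\|D^jU^\rho\|_0=\rho^{r-j}\|D^jU\|_0.
\end{equation}

\section{Integer regularity: marking finitely many orbits}

In this section $r=\ell\geq2$ is an integer. We prove Theorem~A with the constants $a,L,N$ of Section~\ref{ss.constants}.

\subsection{Reduction to a perturbation along one segment}

\begin{prop}\label{p.one}
Let $f\in\Diff^r(M)\cap\cB_\Lambda$, let $(x_n,\xi_n)$ be an $L$-segment for $f$ of length $m\leq N$, and put $X=\{f^k(x_0):|k|\leq N\}$. Let $u$ be a smooth map with $\|u\|_r\leq3a$ whose support is disjoint from $X$.

Then for every $\eta>0$ there is a smooth map $u'$, with $\|u'\|_0$ arbitrarily small and with support in an arbitrarily small neighborhood of $X$, such that $\|u+u'\|_r\leq3a$ and
$$\dist(g(x_0),X)<\eta\qquad\text{for every }g\in Z_K(f_{u+u'}).$$
\end{prop}

\begin{proof}[Proof of Theorem A from Proposition~\ref{p.one}]
Let $f\in\cH\cap\cB_\Lambda$. Its set of periodic points is countable, as is each orbit. So Lemma~\ref{l.segment} provides a sequence of distinct infinite orbits, with dense union, each carrying an $L$-segment of length at most $N$. Let $x^j$ be the initial point of the $j$th segment. The finite sets $X_j=\{f^k(x^j):|k|\leq N\}$ are pairwise disjoint.

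Fix $J\geq1$ and consider the compact sets
$$\cC_j=\{g\in\cB_K:\dist(g(x^j),X_j)\geq1/J\},\qquad1\leq j\leq J.$$
Starting from $u=0$, apply Proposition~\ref{p.one} to the first $J$ segments in turn. At step $j$ we add to $u$ a map $u'$, with $\|u'\|_0\leq J^{-2}$ and with support disjoint from $X_{j+1},\dots,X_J$, such that $f_{u+u'}$ commutes with no element of $\cC_j$. By Lemma~\ref{l.closed}, if $\|u'\|_0$ is small enough, then $f_{u+u'}$ still commutes with no element of $\cC_1,\dots,\cC_{j-1}$.

Let $h_J$ be the diffeomorphism obtained after $J$ steps. By \eqref{e.a}, $\|h_J-f\|_r<\ve$. Moreover $h_J\to f$ uniformly as $J\to\infty$.

Let $g$ be any accumulation point of a sequence $g_J\in Z_K(h_J)$. Then $g\in Z_K(f)$ and $g(x^j)\in X_j$ for all $j$. By Lemma~\ref{l.glue}, $g=f^k$ with $|k|\leq N$. Since $\cB_K$ is compact, it follows that for large $J$ every element of $Z_K(h_J)$ is within $\eta$ of one of these iterates. We take $f'=h_J$.
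\end{proof}

\subsection{Construction of the perturbation}

\begin{proof}[Proof of Proposition~\ref{p.one}]
For $0\leq n<m$, put
$$U_n(z)=\chi(z/R)\,(W_n(z)-W_n(0)).$$
We take $R$ so large that $[U_n]_r\leq3$, by Lemma~\ref{l.cutoff}, and that $\chi(z/R)=1$ for $|z|\leq2\ell\Gamma+1$. Define
$$u_\rho(z)=a\sum_{n=0}^{m-1}U_n^\rho(z-x_n),\qquad h_\rho=f_{u+u_\rho}.$$
For small $\rho$, the supports of the summands and of $u$ are pairwise disjoint. As $r$ is an integer, the norm $\|\cdot\|_r$ of such a sum is the largest of the norms of its terms. So \eqref{e.scale} gives $\|u+u_\rho\|_r\leq3a$, and $h_\rho\in\cB_{2\Lambda}$. We show that $u'=u_\rho$ has the required property for all small $\rho$.

If not, there are $g_\rho\in Z_K(h_\rho)$, along a sequence $\rho\to0$, that converge to some $g\in Z_K(f_u)$ with $g(x_0)\notin X$. Since $f_u=f$ on $X$, an equality $g(x_n)=x_{n'}$ with $0\leq n,n'<m$ would give $g(x_0)=f_u^{n'-n}(x_0)\in X$. Hence, for small $\rho$, the points $y_n=g_\rho(x_n)$, $n<m$, stay at a definite distance from the support of $u_\rho$.

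The map $u+u_\rho$ and its derivative vanish at $x_0,\dots,x_{m-1}$. Our segment is therefore also an $L$-segment for $h_\rho$. Consider its configuration for the pair $(h_\rho,g_\rho)$, and take $t=0$. The probes $\mathbf x_n$ and the number $\sigma$ do not depend on $\rho$.

For any fixed $C^r$ map $b$, we have $\sD b\to0$ uniformly on bounded probes. Indeed, by uniform continuity of the $r$th derivative, for $|w|=O(\rho)$,
$$\rho^{-r}\Delta_{\rho v}^r(b\circ\psi_x)(w)=D^r(b\circ\psi_x)(0)(v,\dots,v)+o(1),$$
and the differences in the direction $v'$ remove the constant. In particular
$$\sD h_\rho(\mathbf y_n)=\sD f_u(\mathbf y_n)\to0.$$
At the probes $\mathbf x_n$, the same observation and \eqref{e.proj} give
$$\sD h_\rho(\mathbf x_n)=\Pi_{x_{n+1}}\sD u_\rho(\mathbf x_n)+o(1)
=a\,\Delta_{v_n}^\ell\Delta_{v_n'}^\ell W_n(0)+o(1).$$
By \eqref{e.signal}, $S_{\rho,0}(h_\rho)\to4^\ell\sigma$. This contradicts Proposition~\ref{p.obstruction}.
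\end{proof}

\section{H\"older regularity: marking the orbits of all nearby maps}

In this section $r$ is not an integer, so that $0<\alpha<1$. We keep the constants of Section~\ref{ss.constants}. Two things change. The differences of the unperturbed map need not tend to zero, and the waves must serve for segments that are not known in advance. A random choice handles both difficulties.

\subsection{Reduction to a perturbation at one scale}

A configuration is \emph{$\eta$-separated} if, for all $0\leq n,n'<m$, we have $|x_n-y_{n'}|\geq\eta$, and also $|x_n-x_{n'}|\geq\eta$ when $n\neq n'$.

\begin{prop}\label{p.random}
There is a set $\cU$ of smooth maps $U\colon\RR^q\to\RR^q$, with $[U]_r\leq3a$ and with uniformly bounded derivatives of orders $0,\dots,\ell$, that has the following property.

Let $b\colon M\to\RR^q$ satisfy $\|b\|_r<\infty$, and let $\eta>0$. For every small enough $\rho$ there is $U\in\cU$ such that every $\eta$-separated configuration satisfies
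$$\max_{0\leq t\leq T_\rho}|S_{\rho,t}(b+U^\rho)|\geq\sigma.$$
\end{prop}

\begin{proof}[Proof of Theorem B from Proposition~\ref{p.random}]
Let $h\in\cH$ and $\ve>0$. Choose $\Lambda$ with $h\in\cB_\Lambda$, and take the constants associated with $K,\Lambda,\ve$. We shall find $h_u$, within $\ve$ of $h$, such that $Z_K(f)\subset\langle f\rangle$ whenever $\|f-h_u\|_r<\delta$. The number $\delta>0$, specified below, depends only on $h$ and on these constants.

\smallskip
\noindent\emph{The perturbation.}
Choose $\rho_i$ and $U_i\in\cU$ inductively by Proposition~\ref{p.random}, with $b=h+\sum_{j<i}U_j^{\rho_j}$ and $\eta=1/i$. We require that $\rho_1$ be small and that $\rho_{i+1}\leq\gamma\rho_i/i$, for a small constant $\gamma$. Put $u=\sum_iU_i^{\rho_i}$.

We bound $[u]_r$ as for a classical lacunary series. For two points at distance $s$, the increment of $D^{\ell-1}U_i^{\rho_i}$, divided by $s^\alpha$, is at most
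$$\min\{3a,\ C(\rho_i/s)^\alpha,\ C(s/\rho_i)^{1-\alpha}\},$$
where $C$ depends only on $\cU$. At most one index $i$ satisfies $\gamma^{1/2}<s/\rho_i<\gamma^{-1/2}$. The other indices contribute $O(\gamma^{\alpha/2}+\gamma^{(1-\alpha)/2})$ in total, which is less than $a$ for small $\gamma$. The derivatives of $u$ of orders $0,\dots,\ell-1$ are $O(\rho_1^\alpha)$. So we can ensure that
$$\|u\|_r\leq4a,\qquad\|u\|_0+\|Du\|_0\leq\delta.$$
By \eqref{e.a}, $h_u\in\cB_{2\Lambda}$ and $\|h_u-h\|_r<\ve$.

By the second inequality in \eqref{e.bound}, the terms of $u$ of index greater than $i$ contribute $O((\rho_{i+1}/\rho_i)^r)=o(1)$ to $S_{\rho_i,t}$. Therefore every configuration that is $\eta$-separated for some $\eta>0$ satisfies
\begin{equation}\label{e.lower}
\liminf_{i\to\infty}\ \max_t|S_{\rho_i,t}(h+u)|\geq\sigma.
\end{equation}

\smallskip
\noindent\emph{Nearby diffeomorphisms.}
Let $\|f-h_u\|_r<\delta$. Then $f$ is within $O(\delta)$ of $h$ in $C^1$, so $f\in\cB_{3\Lambda}\cap\cH_{2N}$ if $\delta$ is small. Take $g\in Z_K(f)$ and an $L$-segment for $f$ of length at most $N$, and form their configuration.

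Each term of $S_{\rho,t}(f)$ has the form $\pm\langle\xi,\sD f(\mathbf x)\rangle$ with $\xi\in T_{f(x)}M$. By \eqref{e.bound} and \eqref{e.proj},
$$\sD f(\mathbf x)=Dp(h(x)+u(x))\,\sD(h+u)(\mathbf x)+O(\delta)+o(1).$$
Here $\sD(h+u)(\mathbf x)$ is bounded, and $Dp(h(x)+u(x))=\Pi_{f(x)}+O(\delta)$. Consequently
$$S_{\rho,t}(f)=S_{\rho,t}(h+u)+O(\delta)+o(1).$$
The constant in $O(\delta)$ is independent of $u$, $f$, $g$ and the segment. We fix $\delta$ so that this term is at most $1/2$ in absolute value. Proposition~\ref{p.obstruction} then gives
$$\limsup_{\rho\to0}\ \max_t|S_{\rho,t}(h+u)|\leq\sigma-1/2.$$

By \eqref{e.lower}, the configuration is not $\eta$-separated for any $\eta>0$. As the points $x_n$ are distinct, this means that $g(x_n)=x_{n'}$ for some $n,n'<m$. Thus $g(x_0)=f^{n'-n}(x_0)$. By Lemma~\ref{l.segment}, almost every orbit of $f$ contains such a point $x_0$. Lemma~\ref{l.glue} shows that $g$ is an iterate of $f$.
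\end{proof}

\subsection{Construction of a random perturbation}

\begin{proof}[Proof of Proposition~\ref{p.random}]
Let
$$\Omega=\{\theta\in\RR^q:1/(2\Gamma)\leq|\theta|\leq2\Gamma\}\times(\RR/2\pi\ZZ)\times S^{q-1}.$$
Let $\cU$ consist of the maps
$$U(z)=a\sum_{\nu\in\ZZ^q}\chi_\nu(z)\,W_{\omega_\nu}(z-R\nu),\qquad\omega_\nu\in\Omega,$$
where $R$ is fixed by Lemma~\ref{l.cutoff} so that $[U]_r\leq3a$. We choose the $\omega_\nu$ independently, with the uniform distribution on $\Omega$. The constants below depend neither on $\rho$ nor on the configuration.

\smallskip
\noindent\emph{One configuration and one value of $t$.}
Fix an $\eta$-separated configuration and put $z_{n,t}=x_n/\rho+tv_n$. The vector $\sD_{\rho,t}U^\rho(\mathbf x_n)$ is a fixed linear combination of the values of $U$ at the points
$$\rho^{-1}\psi_{x_n}\bigl(\rho(t+i)v_n+\rho jv_n'\bigr)=z_{n,t}+iv_n+jv_n'+O(\rho T_\rho^2),\qquad0\leq i,j\leq\ell.$$
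For a suitable constant $C_1$, it therefore depends only on the $\omega_\nu$ with $\nu$ in
$$I_{n,t}=\{\nu:|R\nu-z_{n,t}|\leq C_1\}.$$
These sets have bounded cardinality. For small $\rho$ they are disjoint for different $n<m$, by separation. Consider
$$Y_t=\sum_{n=0}^{m-1}\langle\xi_{n+1},\sD_{\rho,t}U^\rho(\mathbf x_n)\rangle.$$
Fix a sign, and suppose that for all $n<m$ and all $\nu\in I_{n,t}$,
$$\omega_\nu=\bigl(\xi_n,\ \langle\xi_n,R\nu-z_{n,t}\rangle,\ \pm\xi_{n+1}/|\xi_{n+1}|\bigr).$$
Then $U(z)=\pm aW_n(z-z_{n,t})$ at the points in question, and \eqref{e.signal} gives $Y_t=\pm4^\ell\sigma+o(1)$. Since $|z-R\nu|$ is bounded on the support of $\chi_\nu$, the variable $Y_t$ is a uniformly Lipschitz function of the boundedly many $\omega_\nu$ involved. Recalling that $\sigma\geq1$, we obtain a constant $\kappa>0$ such that, for small $\rho$,
\begin{equation}\label{e.kappa}
\mathbb P(Y_t\geq2\sigma)\geq\kappa,\qquad\mathbb P(Y_t\leq-2\sigma)\geq\kappa.
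\end{equation}

\smallskip
\noindent\emph{One configuration and many values of $t$.}
By \eqref{e.pi}, $|v_n|\geq\pi/\Gamma$. Let $t$ run through the multiples of $C_2=C_1\Gamma$ in $[0,T_\rho]$. For each $n$, the sets $I_{n,t}$ are then pairwise disjoint. The separation $\eta/\rho$ is much larger than $T_\rho$. So for small $\rho$ all the sets $I_{n,t}$ are pairwise disjoint, and none of their indices affects any of the terms $\sD_{\rho,t'}U^\rho(\mathbf y_{n'})$ with $n'<m$ and $t'\in[0,T_\rho]$.

Condition on the $\omega_\nu$ whose indices lie outside these sets. The variables $Y_t$ remain independent and keep their distributions, and $S_{\rho,t}(b+U^\rho)$ becomes the sum of $Y_t$ and a constant. Whatever the sign of this constant, \eqref{e.kappa} shows that the sum has absolute value at least $2\sigma$ with probability at least $\kappa$. Hence
\begin{equation}\label{e.prob}
\mathbb P\Bigl(\max_t|S_{\rho,t}(b+U^\rho)|<2\sigma\Bigr)\leq(1-\kappa)^{T_\rho/C_2}.
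\end{equation}
As $T_\rho=(\log\rho)^2$, this bound tends to zero faster than every power of $\rho$.

\smallskip
\noindent\emph{All configurations.}
For each $m\leq N$, the $\eta$-separated configurations of length $m$ form a bounded subset of a Euclidean space. Choose in it a $\rho^{r+1}$-dense subset whose cardinality is at most a fixed power of $1/\rho$. By \eqref{e.prob}, for small $\rho$ there is $U\in\cU$ such that $\max_t|S_{\rho,t}(b+U^\rho)|\geq2\sigma$ for all the chosen configurations.

The $C^1$ norm of $b+U^\rho$ is bounded, and $\psi_x(w)$ is smooth in $(x,w)$. So $S_{\rho,t}(b+U^\rho)$ is a Lipschitz function of the configuration, with constant $O(\rho^{-r})$. The number $\sigma$ is Lipschitz with bounded constant. Every $\eta$-separated configuration therefore satisfies
$$\max_t|S_{\rho,t}(b+U^\rho)|\geq2\sigma-O(\rho)\geq\sigma$$
when $\rho$ is small.
\end{proof}

This completes the proof of Theorem~B, and with it the proof of the Main Theorem.

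\begin{thebibliography}{DWWX}

\bibitem[BCVW]{BCVW} Bonatti, C.; Crovisier, S.; Vago, G.; Wilkinson, A.,
Local density of diffeomorphisms with large centralizers.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{41} (2008), 925--954.

\bibitem[BCW]{BCW} Bonatti, C.; Crovisier, S.; Wilkinson, A.,
The $C^1$ generic diffeomorphism has trivial centralizer.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{109} (2009), 185--244.

\bibitem[Bu]{Bu} Burslem, L.,
Centralizers of partially hyperbolic diffeomorphisms.
\emph{Ergodic Theory Dynam. Systems} \textbf{24} (2004), 55--87.

\bibitem[DWWX]{DWWX} Damjanovi\'c, D.; Wilkinson, A.; Wu, C.; Xu, D.,
On ergodicity and symmetry for affine systems. Preprint (2026), arXiv:2611.14187.

\bibitem[Fi]{Fi} Fisher, T.,
Trivial centralizers for Axiom A diffeomorphisms.
\emph{Nonlinearity} \textbf{21} (2008), 2505--2517.

\bibitem[Ki]{Ki} King, J.,
The commutant is the weak closure of the powers, for rank-1 transformations.
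\emph{Ergodic Theory Dynam. Systems} \textbf{6} (1986), 363--384.

\bibitem[Ko]{Ko} Kopell, N.,
Commuting diffeomorphisms. In \emph{Global Analysis},
Proc. Sympos. Pure Math. XIV, AMS (1970), 165--184.

\bibitem[PM]{PM} Palis, J.; de Melo, W.,
\emph{Geometric Theory of Dynamical Systems}. Springer (1982).

\bibitem[PY1]{PY1} Palis, J.; Yoccoz, J.-C.,
Rigidity of centralizers of diffeomorphisms.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{22} (1989), 81--98.

\bibitem[PY2]{PY2} Palis, J.; Yoccoz, J.-C.,
Centralizers of Anosov diffeomorphisms on tori.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{22} (1989), 99--108.

\bibitem[Pe]{Pe} Petkovi\'c, B.,
Topological centralizers of perturbations of ergodic toral automorphisms with two dimensional center.
Preprint (2026), arXiv:2608.22106.

\bibitem[Pu]{Pu} Pugh, C.,
The closing lemma. \emph{Amer. J. Math.} \textbf{89} (1967), 956--1009.

\bibitem[RV]{RV} Rocha, J.; Varandas, P.,
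The centralizer of $C^r$-generic diffeomorphisms at hyperbolic basic sets is trivial.
arXiv:1606.00132.

\bibitem[Sm1]{Sm1} Smale, S.,
Dynamics retrospective: great problems, attempts that failed.
\emph{Phys. D} \textbf{51} (1991), 267--273.

\bibitem[Sm2]{Sm2} Smale, S.,
Mathematical problems for the next century.
\emph{Math. Intelligencer} \textbf{20} (1998), 7--15.

\bibitem[To]{To} Togawa, Y.,
Centralizers of $C^1$-diffeomorphisms.
\emph{Proc. Amer. Math. Soc.} \textbf{71} (1978), 289--293.

\end{thebibliography}

\end{document}
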